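\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\map}{\dashrightarrow}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\CY}{\operatorname{CY}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{say}[thm]{}
\numberwithin{equation}{thm}
\newcommand{\Claim}{\medskip\refstepcounter{equation}{\it Claim \theequation.}\ }

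\title{Cremona transformations that are not\\ products of volume preserving maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for $n\geq 3$, the complex Cremona group $\Bir(\PP^n)$ is not generated by volume preserving transformations. This remains true if we allow all Calabi--Yau pairs on all birational models, with arbitrary singularities, and all birational contractions between varieties with pseudo-effective anticanonical class.
\end{abstract}

By the theorem of Noether and Castelnuovo, every birational self-map of the complex projective plane is a product of linear maps and of copies of $(x,y)\mapsto(1/x,1/y)$. Each of these generators preserves, up to a scalar, a rational 2-form without zeros. No comparable set of generators is known in higher dimensions, and the maps that preserve such a form are among the few that can be studied systematically. They have their own Sarkisov program \cite{CK}, and the groups attached to particular forms are investigated in \cite{Bla,ACM,LoZ}.

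A single form accounts for only a small part of $\Bir(\PP^n)$, but it is natural to ask whether all of them together generate it. The most concrete version of the question is whether the linear maps and the maps with Jacobian determinant 1 generate $\Bir(\PP^n)$.

More generally, call $g\in\Bir(\PP^n)$ {\it volume preserving} if $g^*\omega=c\,\omega$, where $c\in\CC^*$ and $\omega\neq 0$ is a rational pluricanonical form that has no zeros on some normal, projective variety birational to $\PP^n$. The form and the variety may depend on $g$, and the poles of $\omega$ are arbitrary. We work over $\CC$ throughout.

\begin{thm}\label{main.thm}
For $n\geq 3$, the volume preserving maps do not generate $\Bir(\PP^n)$.
\end{thm}

The maps that cannot be factored are easy to describe.

\begin{exmp}\label{main.exmp}
Fix a point $o\in\PP^2$. Let $G_{00},G_{01},G_{10},G_{11}$ be general cubic forms vanishing at $o$, and let $q_0,q_1$ be general forms of degree $d$ on $\PP^{n-2}$. A general point of $\PP^{n-2}$ determines the pencil of cubics spanned by
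$$
q_0G_{00}+q_1G_{01}\quad\mbox{and}\quad q_0G_{10}+q_1G_{11}.
$$
Let $\beta$ be the birational involution of $\PP^{n-2}\times\PP^2$ that acts on each smooth cubic of each pencil as the inverse for the group law with origin $o$. If $d\geq n$ then $\beta$ is not a product of volume preserving maps.

The bound is sharp. For $d\leq n-1$, the first of the two hypersurfaces together with $n-1-d$ hyperplanes of $\PP^{n-2}$ is an anticanonical divisor, and $\beta$ multiplies the corresponding form by $-1$.

The data can be chosen over $\QQ$, so Theorem~\ref{main.thm} holds over every subfield of $\CC$.
\end{exmp}

We can go further and allow chains of maps in which both the variety and the anticanonical divisor change from step to step. The anticanonical class need not even be effective. Definition~\ref{cy.defn} introduces a class of {\it Calabi--Yau maps} that contains the crepant maps of Calabi--Yau pairs and the birational contractions of varieties with $-K$ pseudo-effective. Let $\CY_n\subset\Bir(\PP^n)$ be the normal subgroup generated by the composites
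$$
\PP^n\stackrel{\chi}{\map}X=X_0\stackrel{\phi_1}{\map}X_1\map\cdots
\stackrel{\phi_r}{\map}X_r=X\stackrel{\chi^{-1}}{\map}\PP^n,
$$
where $\chi$ is any birational map and the $\phi_i$ are Calabi--Yau maps.

\begin{thm}\label{quot.thm}
For $n\geq 3$, the group $\Bir(\PP^n)/\CY_n$ surjects onto a free product of continuum many copies of $\ZZ/2$. For $d\geq n$, the involutions of Example~\ref{main.exmp} have nontrivial image.
\end{thm}

Some restriction on the zeros of $\omega$ is needed for our examples, since every element of finite order preserves some rational volume form. I do not know whether Theorem~\ref{main.thm} stays true when zeros are allowed.

The subgroup generated by the volume preserving maps is large.

\begin{exmp}\label{large.exmp}
Let $x=(x_1,\dots,x_{n-1})$ and $y$ be affine coordinates. The forms $dx\wedge dy$ and $dx\wedge dy/y$ have no zeros on $\PP^n$. Polynomial automorphisms preserve the first one up to a scalar, and so does every linear map, in suitable coordinates.

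Next consider the Jonqui\`eres maps, that is, the maps that preserve the family of lines $x=\mbox{const}$. They are generated by
$$
y\mapsto y+1,\quad y\mapsto a(x)y,\quad y\mapsto 1/y\quad\mbox{and}\quad
(x,y)\mapsto\bigl(g(x),\,y/\operatorname{Jac}(g)\bigr),
$$
where $g\in\Bir(\PP^{n-1})$. All of these are volume preserving. Thus Theorem~\ref{main.thm} strengthens the theorem of Blanc, Lamy and Zimmermann \cite{BLZ} that linear and Jonqui\`eres maps do not generate $\Bir(\PP^n)$.
\end{exmp}

\begin{defn}\label{cy.defn}
A divisor is called {\it $\QQ$-effective} (resp.\ {\it $\RR$-effective}) if it is $\QQ$-linearly (resp.\ $\RR$-linearly) equivalent to an effective divisor. For $\QQ$-divisors the two notions agree.

Let $\phi:X_0\map X_1$ be a birational map of normal, projective varieties. Resolve it by birational morphisms $g_i:Z\to X_i$, where $Z$ is smooth and projective. Let $N$ be the sum of the prime divisors on $Z$ that are exceptional for both $g_0$ and $g_1$. We say that $\phi$ is a {\it Calabi--Yau map} if, for some such $Z$ and for every big $\RR$-divisor $M$ on $Z$,
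\begin{equation}\label{cy.eq}
-K_Z+M\ \mbox{is $\RR$-linearly equivalent to a divisor that is effective outside $N$.}
\end{equation}
This property passes to every higher resolution $Z'\to Z$. Indeed, a big divisor on $Z'$ is $\RR$-linearly equivalent to the sum of an effective divisor and the pull-back of a small ample divisor, and the new exceptional divisors become part of $N$.

The following maps, and their inverses, are Calabi--Yau maps.
\begin{enumerate}
\item[(a)] Maps such that $\phi^*\omega_1=c\,\omega_0$, where $\omega_i$ is a rational $m$-canonical form without zeros on $X_i$. Here $-\frac1m\dv_Z(\omega_0)$ is effective outside $N$. In particular, $\CY_n$ contains every volume preserving map.
\item[(b)] Crepant maps $(X_0,\Delta_0)\map(X_1,\Delta_1)$, where the $\Delta_i$ are effective $\RR$-divisors and $K_{X_i}+\Delta_i\equiv 0$. Again the common crepant pull-back is effective outside $N$. As for the numerical Calabi--Yau pairs of \cite{Kol}, the coefficients of $\Delta_i$ may exceed 1.
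\item[(c)] Birational contractions, that is, maps whose inverse contracts no divisor, provided $-K_{X_0}$ is pseudo-effective. By this we mean that $-K_{X_0}+L$ is $\QQ$-effective for every ample $\QQ$-divisor $L$. Here $N$ consists of all the $g_0$-exceptional divisors.
\end{enumerate}
\end{defn}

\begin{defn}\label{tall.defn}
Let $k$ be the function field of a variety of positive dimension. A {\it Bertini surface} over $k$ is a smooth del~Pezzo surface $S$ of degree 1 obtained by blowing up a closed point of degree 8 in $\PP^2_k$. Thus $\Pic(S)$ has rank 2. Let $H$ be the pull-back of a line and $\beta$ the Bertini involution. Then $H+\beta^*H\sim -6K_S$, and $H-\beta^*H$ spans the orthogonal complement of $K_S$.

Let $B$ be a smooth, projective model of $k$. A {\it family} for $S$ over $B$ is a morphism $\pi:Z\to B$, with $Z$ smooth and projective, together with a birational morphism $p:Z_k\to S$ from its generic fiber. We write a divisor on $Z$ as the sum $D=D^h+D^v$ of its horizontal and vertical parts. We identify horizontal divisors with divisors on $Z_k$ and set $D_S:=p_*(D^h)$. If $\Delta$ is an $\RR$-divisor on $S$, the horizontal divisor $\Delta_Z$ is defined by
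$$
K_{Z_k}+\Delta_Z=p^*(K_S+\Delta).
$$

We say that $S$ is {\it tall} if there are a model $B$ and a big $\QQ$-divisor $\Lambda$ on $B$ such that
\begin{equation}\label{tall.eq}
K_Z+\Delta_Z-\pi^*\Lambda\quad\mbox{is $\QQ$-effective}
\end{equation}
for every family over $B$ and every effective $\QQ$-divisor $\Delta\sim_\QQ -K_S$. For a tall surface we fix $B$, choose $\Lambda$ effective, and consider only families over $B$.

Every effective $\RR$-divisor $\Delta\equiv -K_S$ is a convex combination of such $\QQ$-divisors. Hence the divisor in (\ref{tall.eq}) is $\RR$-effective for these $\Delta$ as well.
\end{defn}

\begin{rem}
Homomorphisms from $\Bir(\PP^n)$, $n\geq 3$, onto free products of copies of $\ZZ/2$ were first constructed in \cite{BLZ}, using relations between Sarkisov links and the boundedness of Fano varieties. The idea of counting Bertini involutions is due to Lamy and Zimmermann \cite{LaZ} for surfaces over non-closed fields, and to Blanc and Yasinsky \cite{BY} for del~Pezzo fibrations over a curve. Our homomorphism is of the same kind. We construct it without the minimal model program, which allows us to deal with pairs that are not log canonical. The other known source of homomorphisms, the motivic invariant of \cite{LS}, does not vanish on volume preserving maps for $n\geq 4$; see \cite{LoZ}.

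Tallness is related to the rigidity of sufficiently twisted del~Pezzo fibrations \cite{Puk}. That such twisting excludes anticanonical divisors on all birational models was shown in \cite{Kry,Kol} for certain non-rational del~Pezzo fibrations and conic bundles. Our varieties are rational, so they have many models with an anticanonical divisor. We show that these models are separated from each other.
\end{rem}

\begin{say}[Outline of the proof of Theorems \ref{main.thm} and \ref{quot.thm}]
The group $\Bir(\PP^n)$ acts on the convex cone of nef and big divisor classes on all models of $\PP^n$. If $\PP^n$ is birationally fibered with generic fiber a tall surface $S$, then the classes $A$ such that $A_S$ is proportional to $K_S$ form a hyperplane, called a wall. For such a class, the fibration is the Iitaka fibration of $K+\tau A$ for a suitable $\tau$. This implies that different walls are disjoint. Recording the walls between $A$ and $gA$ then gives a homomorphism onto a free product.

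Next we show in Theorem~\ref{nocross.thm} that a Calabi--Yau map crosses no wall. At a crossing, the anticanonical divisor would induce an effective divisor on $S$ that violates (\ref{tall.eq}).

It remains to prove that the surfaces in Example~\ref{main.exmp} are tall. This comes down to a local estimate for anticanonical divisors, which is proved in the last section. Only the cuspidal cubics need extra work there.
\end{say}

\subsection*{Walls}

We start by describing some adjoint divisors on a family for a tall surface.

\begin{lem}\label{adjoint.lem}
Let $S$ be tall and $\pi:Z\to B$ a family for $S$. Let $P$ be a big $\RR$-divisor on $Z$ that is nef on $Z_k$. Assume that $\tau P_S\equiv -K_S$ for some $\tau>0$. Then
$$
K_Z+\tau P\sim_\RR\pi^*\Lambda+R+V,
$$
where $V$ is effective and vertical, and $R$ is an effective, horizontal divisor whose support is the union of all the $p$-exceptional curves.
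\end{lem}

\begin{proof}
Over $\bar k$, factor $p$ into point blow-ups and let $E_i$ be the total transforms of the exceptional curves. Write $\tau P|_{Z_k}\equiv -p^*K_S-\sum m_iE_i$. This class is nef and big, so $\sum m_i^2<K_S^2=1$. Thus
$$
K_{Z_k}+\tau P|_{Z_k}\equiv R:=\textstyle\sum(1-m_i)E_i,
$$
and all the coefficients $1-m_i$ are positive.

Choose an effective $\Theta\sim_\RR\tau P$ and set $\Delta:=\Theta_S$. Then $\Delta_Z=\Theta^h-R$, since the two sides are numerically equivalent on $Z_k$ and have the same push-forward to $S$. By (\ref{tall.eq}),
$$
K_Z+\Theta^h-R\sim_\RR\pi^*\Lambda+V'
$$
for some effective $V'$. It is numerically trivial on $Z_k$, hence vertical. Set $V:=V'+\Theta^v$.
\end{proof}

\begin{defn}\label{wall.defn}
Fix $n\geq 3$ and set $F:=\CC(\PP^n)$. Let $\cA$ be the set of nef and big $\QQ$-divisor classes on the smooth, projective models of $F$, where a class is identified with its pull-backs. Any finitely many classes live on a common model, so $\cA$ is a convex cone over $\QQ$. Segments in $\cA$ are understood to consist of rational points. The group $\Bir(\PP^n)$ acts linearly on $\cA$.

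A {\it wall} $W=(k,S)$ consists of a subfield $\CC\subset k\subset F$ and a model $S$ of $F/k$ that is a tall Bertini surface. Given $A\in\cA$, we pull it back to a family for $S$ and set
$$
\ell_W(A):=A_S\cdot(H-\beta^*H).
$$
This does not depend on the family. We say that $A$ {\it lies on} $W$ if $\ell_W(A)=0$. Equivalently, $\tau A_S\equiv -K_S$ for some rational $\tau>0$. The Bertini involution of $S$ gives an element $\beta_W\in\Bir(\PP^n)$, and $\ell_W(\beta_WA)=-\ell_W(A)$.

Two walls $(k,S)$ and $(k',S')$ have the same {\it type} if $S$ and $S'$ become isomorphic under some $\CC$-isomorphism $k\cong k'$. The group $\Bir(\PP^n)$ permutes the walls and preserves their types. Let $\mathbf G$ be the free product of copies of $\ZZ/2$, one for each type, and let $\iota(W)\in\mathbf G$ be the generator corresponding to $W$.
\end{defn}

Given a family $Z$ for $S$, take general members of $|H|$ and $|\beta^*H|$ on a general closed fiber. They give curves $\gamma,\gamma'\subset Z$ such that
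$$
M\cdot\gamma=M_S\cdot H\quad\mbox{and}\quad M\cdot\gamma'=M_S\cdot\beta^*H
$$
for every divisor $M$ on $Z$. In particular, both are nonnegative on pseudo-effective divisors, and $K_Z\cdot\gamma=K_Z\cdot\gamma'=-3$.

\begin{lem}\label{disjoint.lem}
A class $A\in\cA$ lies on at most one wall.
\end{lem}

\begin{proof}
Given two walls, there is a model $Z$ that carries $A$ and is a family for both. It is thus enough to recover a wall $(k,S)$ through $A$ from the pair $(Z,A)$.

Let $\tau A_S\equiv -K_S$. Then $K_Z+\tau A$ is $\QQ$-effective by Lemma~\ref{adjoint.lem}, while $(K_Z+\tau'A)\cdot\gamma<0$ for $\tau'<\tau$. So $\tau$ is the least number such that $K_Z+\tau A$ is pseudo-effective.

On $Z_k$ we have $K_Z+\tau A\sim_\QQ R$, and $R$ is exceptional. Hence the ratio of any two sections of a multiple of $K_Z+\tau A$ lies in $k$. These ratios generate $k$, since $K_Z+\tau A-\pi^*\Lambda$ is $\QQ$-effective and $\Lambda$ is big. This recovers $k$, and so also $Z_k$. Finally, $R$ is the only effective divisor on $Z_k$ that is $\QQ$-linearly equivalent to $K_Z+\tau A$, and $S$ is obtained by contracting its support.
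\end{proof}

\begin{lem}\label{finite.lem}
A segment $[A_0,A_1]\subset\cA$ meets only finitely many walls.
\end{lem}

\begin{proof}
Let $Z_0$ be a smooth model that carries $A_0$ and $A_1$. It is rational, so $K_{Z_0}$ is not pseudo-effective. Hence there is a $\tau_0>0$ such that $K_{Z_0}+\tau A$ is not pseudo-effective for $0\leq\tau<\tau_0$ and $A\in[A_0,A_1]$. Choose an ample $\QQ$-divisor $L$ on $Z_0$ such that $A_0-L$ and $A_1-L$ are big.

Assume that $A\in[A_0,A_1]$ lies on $W$, with $\tau A_S\equiv -K_S$. Pushing Lemma~\ref{adjoint.lem} forward to $Z_0$ shows that $\tau\geq\tau_0$. Denote the images of $\gamma,\gamma'$ on $Z_0$ by the same letters. Then
$$
L\cdot\gamma\leq A\cdot\gamma=3/\tau\leq 3/\tau_0,
$$
and the same holds for $\gamma'$. Curves of bounded degree lie in finitely many numerical classes, so there are only finitely many possibilities for the restriction of $\ell_W=\gamma-\gamma'$ to the segment. Two walls that meet the segment and have the same restriction share a point. They are equal by Lemma~\ref{disjoint.lem}.
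\end{proof}

If $A,A'\in\cA$ lie on no wall, let $W_1,\dots,W_j$ be the walls that we meet as we move along the segment from $A$ to $A'$, in this order. Set
$$
\langle A,A'\rangle:=\iota(W_1)\cdots\iota(W_j)\in\mathbf G.
$$

\begin{prop}\label{hom.prop}
If $A,A',A''$ lie on no wall then $\langle A,A'\rangle\langle A',A''\rangle=\langle A,A''\rangle$. For fixed $A$, the map
$$
\Phi:\Bir(\PP^n)\to\mathbf G,\qquad \Phi(g):=\langle A,gA\rangle
$$
is a surjective homomorphism, and $\Phi(\beta_W)$ is conjugate to $\iota(W)$ for every wall $W$.
\end{prop}

\begin{proof}
Map a triangle affinely to $\cA$, sending its vertices to $A,A',A''$. The preimage of a wall is either empty or a chord joining interior points of two sides. By Lemmas~\ref{disjoint.lem} and \ref{finite.lem}, there are finitely many chords and they are disjoint. Hence, if there are any chords, one of them has endpoints that are consecutive along the boundary. Its two letters cancel in the cyclic word read along the boundary. By induction this word is trivial, which is the first assertion. Since $\langle gA,gA'\rangle=\langle A,A'\rangle$, it follows that $\Phi$ is a homomorphism.

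Let $C$ be any class on a wall $W$; for instance $C=A+\beta A$, where $\beta:=\beta_W$. Let $W_1,\dots,W_j$ be the walls met along $[A,C]$ before reaching $C$, and set $u:=\iota(W_1)\cdots\iota(W_j)$. We claim that
\begin{equation}\label{conj.eq}
\Phi(\beta)=u\,\iota(W)\,u^{-1}.
\end{equation}
A wall that meets the convex hull of $A,C,\beta A,\beta C$ meets a segment joining two of these points, so there are only finitely many such walls. The segment $[C,\beta C]$ lies on $W$, hence it misses the others. Thus, for $C'\in[A,C)$ close to $C$, the segment $[C',\beta C']$ crosses $W$ and no other wall. Moreover, $\langle A,C'\rangle=u$ and $\langle\beta C',\beta A\rangle=u^{-1}$. This proves (\ref{conj.eq}).

By induction on $j$, the $\iota(W_i)$ are in the image of $\Phi$. So is $\iota(W)$ by (\ref{conj.eq}).
\end{proof}

\subsection*{Calabi--Yau maps and walls}

We use the divisorial Zariski decomposition of \cite[Sec.~III.1]{Nak}. Let $M$ be a big $\RR$-divisor on a smooth, projective variety. For a prime divisor $E$, let $\sigma_E(M)$ be the infimum of the coefficients of $E$ in the effective divisors that are $\RR$-linearly equivalent to $M$. Then $\sigma_E$ is continuous on the big cone and vanishes on nef and big classes. The {\it positive part} $P:=M-\sum_E\sigma_E(M)E$ satisfies $\sigma_E(P)=0$ for every $E$.

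\begin{thm}\label{nocross.thm}
Let $X_0,X_1$ be normal, projective models of $F$ such that the induced map $X_0\map X_1$ is a Calabi--Yau map. Let $A_i\in\cA$ be the class of an ample divisor on $X_i$. Then the segment $[A_0,A_1]$ meets no wall.
\end{thm}

\begin{proof}
Assume to the contrary that it meets $W=(k,S)$, that is, $\ell_W(A_0)\ell_W(A_1)\leq 0$. Choose $g_i:Z\to X_i$ and $N$ as in Definition~\ref{cy.defn}, such that $Z$ is also a family for $S$. Represent $A_i$ by the pull-back of a divisor on $X_i$. For real $s\in[0,1]$ set $A_s:=(1-s)A_0+sA_1$.

First we replace the segment by a path that is adapted to $N$. Choose a Cartier divisor $L$ on $X_0$ such that $L\geq(g_0)_*A_i$ for $i=0,1$. Then choose $c\geq 0$ such that, for every $s$, the inequality $A_s+cN\geq g_0^*L$ holds along every component of $N$. Let $P_s$ be the positive part of $A_s+cN$. Since $A_s$ is nef and big,
$$
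A_s\leq P_s\leq A_s+cN.
$$

\Claim\label{sat.claim}
A divisor that is $\RR$-linearly equivalent to a positive multiple of $P_s$ and is effective outside $N$ is effective.
\medskip

After scaling, write the divisor as $P_s+\Xi$, where $\Xi$ is a real combination of principal divisors. Then $A_s+\Xi$ is effective outside $N$. Since $N$ is $g_0$-exceptional, $L+(g_0)_*\Xi\geq 0$, and so $g_0^*L+\Xi\geq 0$. By the choice of $c$, the divisor $A_s+cN+\Xi$ is effective along $N$ too. Its coefficients are therefore at least the $\sigma_E(A_s+cN)$. That is, $P_s+\Xi\geq 0$, proving the claim.
\medskip

The divisors $P_s$ depend continuously on $s$. Since $N$ is exceptional for both $g_0$ and $g_1$, we have $P_0=A_0$ and $P_1=A_1$. Thus there is an $s$ such that $P:=P_s$ satisfies $\tau P_S\equiv -K_S$ for some $\tau>0$. Every curve on $Z_k$ appears with arbitrarily small coefficient in an effective divisor equivalent to $P$, so $P$ is nef on $Z_k$. By Lemma~\ref{adjoint.lem},
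$$
K_Z+\tau P\sim_\RR\Gamma:=\pi^*\Lambda+R+V,\quad\mbox{where $\Gamma\geq 0$ and $\Gamma_S=0$.}
$$

Now fix $\epsilon>0$. By (\ref{cy.eq}) there is a divisor $D\sim_\RR -K_Z+\epsilon\tau P$ that is effective outside $N$. Then $D+\Gamma\sim_\RR(1+\epsilon)\tau P$ is effective by Claim~\ref{sat.claim}. Since $\Gamma_S=0$, we conclude that
$$
\Delta:=\tfrac1{1+\epsilon}D_S\equiv -K_S\quad\mbox{is effective.}
$$
On $Z_k$ we have $D^h\equiv -(1+\epsilon)K_{Z_k}+\epsilon R$, hence $(1+\epsilon)\Delta_Z=D^h-\epsilon R$. Therefore
$$
(1+\epsilon)(K_Z+\Delta_Z)=(1+\epsilon)K_Z+D-D^v-\epsilon R\sim_\RR\epsilon\Gamma-D^v-\epsilon R.
$$
By (\ref{tall.eq}), the divisor $\epsilon\Gamma-D^v-\pi^*\Lambda$ is $\RR$-effective.

Intersect it with $A_0^{n-1}$. This class is nonnegative on effective divisors and zero on the components of $N$, so $D^v\cdot A_0^{n-1}\geq 0$. We obtain
$$
\epsilon\,\bigl(\Gamma\cdot A_0^{n-1}\bigr)\geq\pi^*\Lambda\cdot A_0^{n-1}.
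$$
The right hand side is positive, since a multiple of $\pi^*\Lambda$ moves. (This is where we use that $\dim B=n-2>0$.) As $\Gamma$ does not depend on $\epsilon$, we get a contradiction for small $\epsilon$.
\end{proof}

\subsection*{Examples of tall surfaces}

Let $f_4,f_6$ be the Aronhold invariants of a ternary cubic form, of degrees 4 and 6. We normalize them so that the Jacobian of a smooth cubic is $y^2=x^3+f_4x+f_6$; see \cite{ARVT}. Then $\delta:=4f_4^3+27f_6^2$ is the discriminant, and $f_4=f_6=0$ iff the cubic has a singularity worse than a node.

Let $U$ be the vector space of cubic forms vanishing at $o$. For $G_{ij}\in U$ set
$$
G:=\textstyle\sum_{i,j=0}^1u_it_jG_{ij}.
$$
Evaluating the invariants on $G$, we view $f_4,f_6,\delta$ as forms of bidegrees $(4,4)$, $(6,6)$ and $(12,12)$ on $\PP^1_u\times\PP^1_t$. We also view $G$ as a pencil of cubics over $\CC(t)$. Let $S^\circ$ be the blow-up of its 8 base points other than $o$.

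\begin{lem}\label{general.lem}
The following hold for general $G_{ij}\in U$.
\begin{enumerate}
\item At a point where $(f_4,f_6)\neq(0,0)$, the restriction of $\delta$ to the line $t=\mbox{\rm const}$ vanishes to order $\leq 2$.
\item At a common zero, $f_4,f_6$ are local coordinates and $\partial f_6/\partial u\neq 0$.
\item $S^\circ$ is a Bertini surface over $\CC(t)$ with nonconstant moduli, and
$$
S^\circ\cong\bigl(y^2=x^3+f_4x+f_6\bigr)\subset\PP(1,1,2,3).
$$
\end{enumerate}
\end{lem}

\begin{proof}
In affine coordinates centered at a given point of $\PP^1\times\PP^1$, write $G=G_0+uG_1+tG_2+utG_3$. The points form a 2-dimensional family. So, for (1) and (2), it is enough to show that the quadruples $(G_0,\dots,G_3)$ for which they fail at the origin have codimension $\geq 3$ in $U^4$.

Outside a subset of codimension 3 in $U$, a singular cubic $G_0$ has either one node, away from $o$ (codimension 1), or one of the following (codimension 2): one node, at $o$; two nodes, away from $o$; a cusp, away from $o$.

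Near a nodal cubic, $\delta$ is a unit times the product of the critical values near the nodes. Suppose that there is one node, where $G_0=z_1z_2+\cdots$ and $G_1=c_0+c_1z_1+c_2z_2+\cdots$. The critical value of $G_0+uG_1$ is $c_0u-c_1c_2u^2+\cdots$. Thus (1) fails only if $c_0=c_1c_2=0$. These are two conditions on $G_1\in U$ if the node is away from $o$, and one condition if it is at $o$. If there are two nodes, then (1) fails only if $G_1$ vanishes at one of them.

At a cuspidal cubic, $df_4$ and $df_6$ are linearly independent on the space of all cubics, as the Weierstrass family shows. Their common kernel contains the tangent space of the $\mathrm{GL}_3$-orbit of $G_0$. This tangent space is not contained in the hyperplane $U$, since $o$ is a smooth point of $G_0$. Thus $df_4,df_6$ stay independent on $U$, and (2) holds for general $G_1,G_2$. In each case the total codimension is $\geq 3$.

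The pencils over $t=0$ and $t=\infty$ are two independent general pencils through $o$. Hence $S^\circ$ is a del~Pezzo surface with nonconstant moduli. The linear system $U\otimes H^0(\PP^1_t,\cO(1))$ embeds $\PP^1_t\times(\PP^2\setminus\{o\})$. By Bertini's theorem, two general members meet there in an irreducible curve $\Sigma$. So the 8 points form one closed point over $\CC(t)$.

Finally, $S^\circ$ has an equation $y^2=x^3+g_4x+g_6$, where $g_4,g_6$ are forms in $u_0,u_1$. The generic cubic of the pencil contains $o$, so it is isomorphic to its Jacobian. Thus $g_4=\lambda^4f_4$ and $g_6=\lambda^6f_6$ for some $\lambda\in\CC(t)(u)$. By (2), the forms $f_4,f_6$ are coprime over $\CC(t)$. Hence $\lambda$ has no poles and $\lambda\in\CC(t)$.
\end{proof}

Fix such $G_{ij}$. Let $T\subset\PP^1_t$ be the finite set consisting of the images of the common zeros of $f_4,f_6$, and of the branch points of the degree 8 cover of $\PP^1_t$ defined by $\Sigma$.

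Let $B$ be a smooth, projective variety and $t:B\to\PP^1$ a surjective morphism that is smooth over $T$. Set $k:=\CC(B)$, $S:=S^\circ\otimes_{\CC(t)}k$ and $h:=t^*\cO(1)$. The equation in Lemma~\ref{general.lem}(3) defines a flat, projective morphism
$$
\pi_Y:Y\to B
$$
with generic fiber $S$, where $x$ and $y$ are twisted by $2h$ and $3h$. Its fibers are normal and Gorenstein, hence so is $Y$.

\begin{prop}\label{tall.prop}
If $\Lambda:=K_B+h$ is big, then $S$ is a tall Bertini surface.
\end{prop}

\begin{proof}
The Stein factorization of $t$ is \'etale over $T$, while the Galois closure of $\CC(\Sigma)/\CC(t)$ is ramified only over $T$. Since $\PP^1$ is simply connected, $k$ and $\CC(\Sigma)$ are linearly disjoint over $\CC(t)$. Thus $S$ is a Bertini surface.

Write a given effective $\Delta\sim_\QQ -K_S$ as $\frac1m\dv_S(\sigma)$, where $\sigma\in H^0(S,-mK_S)$. In the chart $u_0=1$, with $u:=u_1$, we can write uniquely
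\begin{equation}\label{section.eq}
\sigma=\Bigl(\textstyle\sum c_{abj}\,u^ax^by^j\Bigr)\Bigl(\dfrac{du\wedge dx}{y}\Bigr)^{-m},
\quad\mbox{where $a+2b+3j\leq m$ and $j\leq 1$.}
\end{equation}
If we multiply a local generator of $h$ by a unit $\varphi$, then $x$, $y$ and $du\wedge dx/y$ are multiplied by $\varphi^{-2}$, $\varphi^{-3}$ and $\varphi$. So $c_{abj}$ is a rational section of $-(m+2b+3j)h$.

Fix an effective divisor $B_0\in|h|$. After multiplying $\sigma$ by an element of $k^*$, we may assume that one nonzero coefficient $c_{abj}$ has divisor $-(m+2b+3j)B_0$. View $\sigma$ as a rational section of $\omega_{Y/B}^{-m}$ and set
$$
D_Y:=\tfrac1m\dv_Y(\sigma)+\pi_Y^*B_0.
$$
Then $D_Y$ restricts to $\Delta$ on $S$, and $K_Y+D_Y\sim_\QQ\pi_Y^*\Lambda$.

Let $E$ be a vertical prime divisor over $Y$. The restriction of $\ord_E$ to $k$ is a multiple of a divisorial valuation $v$; see \cite[Lem.~4.1]{BHJ}. Let $D$ be the closure of $\Delta$ in $\cS:=Y\times_B\operatorname{Spec}\cO_v$. By our normalization, $\min v(c_{abj})\leq -m\,v(B_0)$. So the pull-back of $D_Y$ to $\cS$ is $\leq D$. By Proposition~\ref{local.prop} below,
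$$
\ord_E(D_Y)\leq\ord_E(D)\leq a(E,Y),
$$
where $a(E,Y)$ denotes the discrepancy.

Now let $\pi:Z\to B$ be a family that dominates $Y$. We have just shown that the pull-back of $K_Y+D_Y$ is $K_Z+\Delta_Z-V$, where $V$ is vertical and effective. Thus $K_Z+\Delta_Z-\pi^*\Lambda\sim_\QQ V$, which is (\ref{tall.eq}). For any other family, (\ref{tall.eq}) follows by push-forward.
\end{proof}

\begin{say}[Proof of Theorems \ref{main.thm} and \ref{quot.thm}]
The identity of $\PP^n$ is a Calabi--Yau map, so the hyperplane class $A$ lies on no wall by Theorem~\ref{nocross.thm}. Proposition~\ref{hom.prop} gives a surjection $\Phi:\Bir(\PP^n)\to\mathbf G$.

Let $g=\chi^{-1}\phi_r\cdots\phi_1\chi$ be a generator of $\CY_n$. Choose an ample divisor on each $X_i$, using the same one on $X_0=X_r$. These define classes $A_i\in\cA$ with $A_0=gA_r$. By Theorem~\ref{nocross.thm}, each $\langle A_{i},A_{i-1}\rangle$ is trivial, hence $\langle A_r,gA_r\rangle=1$. Therefore
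$$
\Phi(g)=\langle A,A_r\rangle\,\langle A_r,gA_r\rangle\,\langle A,A_r\rangle^{-1}=1.
$$

In Example~\ref{main.exmp}, let $B$ be the blow-up of $\PP^{n-2}$ along $(q_0=q_1=0)$, and set $t:=q_1/q_0$. (For $n=3$ we have $B=\PP^1$.) Since the $q_i$ are general, $t$ is smooth over $T\cup\{\infty\}$. The class $K_B+h$ is the pull-back of $\cO_{\PP^{n-2}}(d-n+1)$, which is big for $d\geq n$. By Proposition~\ref{tall.prop} we get a wall $W$ with $\beta_W=\beta$. Thus $\Phi(\beta)\neq 1$ by Proposition~\ref{hom.prop}. This proves Theorem~\ref{main.thm} and the assertion of Example~\ref{main.exmp}.

It remains to count the types; clearly there are at most continuum many. For all but finitely many $\lambda\in\CC$, the function $t+\lambda$ also defines a tall surface $S_\lambda$ over $k$. We show that only finitely many $S_\lambda$ have the same type as a given $S_\mu$.

By Lemma~\ref{general.lem}(3), some rational function on the moduli space of degree 1 del~Pezzo surfaces takes a nonconstant value $J\in\CC(t)$ on $S^\circ$. If an automorphism $\rho$ of $k/\CC$ carries $S_\lambda$ to $S_\mu$, then $J(\rho(t)+\lambda)=J(t+\mu)$. This leaves finitely many possibilities for $\rho(t)+\lambda\in k$. If two values of $\lambda$ gave the same element, then some automorphism of $k$ would send $t$ to $t+c$ with $c\in\CC^*$.

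For $n=3$ this is impossible, since the critical values of $t$ form a finite, nonempty subset of $\CC$. For $n\geq 4$, the fibers of $t$ over $a,a+c,a+2c,\dots$ would be birational for very general $a$. They are smooth hypersurfaces with ample canonical class, so they would be isomorphic. But a general pencil of such hypersurfaces has nonconstant moduli. \qed
\end{say}

\subsection*{Anticanonical divisors on Weierstrass models}

We prove the estimate used in Proposition~\ref{tall.prop}. The main tool is inversion of adjunction \cite{Kaw}, in the following form. Let $X$ be normal and Gorenstein, $X_0\subset X$ a normal Cartier divisor, and $D$ an effective $\QQ$-Cartier divisor whose support does not contain $X_0$. If $(X_0,D|_{X_0})$ is log canonical at a point, then so is $(X,X_0+D)$.

Over an algebraically closed field of characteristic 0, consider a surface
$$
X=\bigl(y^2=x^3+f_4x+f_6\bigr)\subset\PP(1,1,2,3)
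$$
whose discriminant $\delta(u_0,u_1)$ is not identically 0. It is normal and Gorenstein. Every $C\in|-K_X|$ is an integral Cartier divisor with $C^2=1$. These curves are smooth at the base point $(u_0=u_1=0)$, and every other point lies on exactly one of them. Only finitely many of them are singular. The next lemma is a local form of known computations of log canonical thresholds; see \cite{Che,ChK}.

\begin{lem}\label{lct.lem}
Let $D\sim_\QQ -K_X$ be effective and $z\in C\in|-K_X|$.
\begin{enumerate}
\item If $C$ is smooth at $z$, then $\mult_zD\leq 1$. In particular, $(X,D)$ is log canonical at $z$.
\item If $C$ has a node at $z$ and the corresponding root of $\delta$ has multiplicity $\leq 2$, then $(X,D)$ is log canonical at $z$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $D=aC+D'$, where $D'$ does not contain $C$. Then $D'\cdot C=1-a$. In case (1), $X$ is smooth at $z$ and $\mult_zD'\leq 1-a$.

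In case (2), the pair $(X,C)$ is log canonical at $z$. By convexity we may thus assume that $a=0$. If the root is simple, then $X$ is smooth at $z$ and $\mult_zD\leq\frac12$. Otherwise $z$ is an $A_1$ point. Resolve it by the crepant blow-up $\tilde X\to X$ with exceptional curve $E$, and write the pull-back of $D$ as $\tilde D+bE$. The birational transform $\tilde C$ satisfies $\tilde C\cdot E=2$, so $0\leq\tilde D\cdot\tilde C=1-2b$. Thus $\tilde D\cdot E=2b\leq 1$, and $(\tilde X,\tilde D+E)$ is log canonical along $E$ by inversion of adjunction. Since $b\leq 1$, so is $(\tilde X,\tilde D+bE)$.
\end{proof}

\begin{say}[Changing the model]\label{model.say}
Let $k$ be a function field over $\CC$, and $v$ a positive multiple of a divisorial valuation of $k$. Let
$$
\cS=\bigl(y^2=x^3+f_4x+f_6\bigr)\subset\PP_{\cO_v}(1,1,2,3)
$$
be a Weierstrass model with smooth generic fiber $S$ and closed fiber $\cS_0$. We assume that the discriminant of $\cS_0$ is not identically 0. After spreading out, $\cS$ is a variety and $\cS_0$ is a Cartier divisor on it, so discrepancies make sense. Log canonicity on $\cS_0$ can be checked over the algebraic closure of the residue field.

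Write $0\neq\sigma\in H^0(S,-mK_S)$ as in (\ref{section.eq}). Let $D\subset\cS$ be the closure of $\frac1m\dv_S(\sigma)$ and set $\theta:=\frac1m\min v(c_{abj})$. Let $w=c\cdot\ord_E$ be an extension of $v$ to $k(S)$, where $E$ is a divisor over $\cS$. Set
$$
\alpha(w):=c\,\bigl(a(E,\cS,\cS_0)+1\bigr)\quad\mbox{and}\quad
\psi(\sigma,w):=\theta+w(D)-\alpha(w).
$$
By inversion of adjunction,
\begin{equation}\label{psi.eq}
\psi(\sigma,w)\leq\theta\quad\mbox{if $(\cS_0,D|_{\cS_0})$ is log canonical at the center of $w$.}
\end{equation}

\Claim\label{psi.claim}
The number $\psi(\sigma,w)$ does not depend on the Weierstrass model. It is unchanged if we replace $k$ by a finite extension and extend $v$ and $w$ compatibly.
\medskip

To see this, realize $v$ by a divisor on a smooth model of $k$. Let $\eta$ be a rational form of top degree with a simple pole along this divisor. Then $\Omega:=\sigma^{-1}\otimes\eta^m$ is a rational $m$-canonical form on $\cS$, and
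$$
\psi(\sigma,w)=-c\,\bigl(\tfrac1m\ord_E(\Omega)+1\bigr).
$$
The right hand side does not involve $\cS$. Under a finite extension, $\eta$ still has a simple pole. By the Hurwitz formula, $\frac1m\ord_E(\Omega)+1$ is multiplied by the ramification index over $E$, while $c$ is divided by it. \qed
\end{say}

\begin{prop}\label{local.prop}
Let $Y\to B$ be as in Proposition~\ref{tall.prop}. Let $E$ be a prime divisor over $Y$ such that $\ord_E|_k=r\cdot v$, where $v$ is a divisorial valuation with value group $\ZZ$ and $r\geq 1$. Set $\cS:=Y\times_B\operatorname{Spec}\cO_v$, and let $D\subset\cS$ be the closure of an effective divisor $\Delta\sim_\QQ -K_S$. Then $\ord_E(D)\leq a(E,Y)$.
\end{prop}

\begin{proof}
Write $\Delta=\frac1m\dv_S(\sigma)$ and scale $\sigma$ so that $\theta=0$. Set $w:=\frac1r\ord_E$ and $\psi:=\psi(\sigma,w)$. The relative canonical class of $Y\to B$ commutes with base change, hence
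$$
a(E,Y)=a(E,\cS)+r\,a(v,B)=r\,\alpha(w)+r-1+r\,a(v,B).
$$
So we need to prove that
\begin{equation}\label{goal.eq}
\psi\leq 1-\tfrac1r+a(v,B).
\end{equation}
The right hand side is nonnegative. If the center of $w$ is not the cusp of an anticanonical curve of $\cS_0$, then $\psi\leq 0$ by Lemma~\ref{general.lem}(1), Lemma~\ref{lct.lem} and (\ref{psi.eq}).

Assume from now on that the center is a cusp. Choose affine coordinates in which the corresponding common zero of $f_4,f_6$ is $u=t=0$. Then $w(u),w(x),w(y)>0$ and $e:=v(t)\geq 1$. The divisor $(t=0)\subset B$ is smooth, so $a(v,B)\geq e-1$. Note that $\frac e4\leq e-\frac1r$ unless $e=r=1$. Thus (\ref{goal.eq}) is implied by the following.

\Claim\label{cusp.claim}
We have $\psi\leq e/4$. If $e=r=1$ then $\psi\leq 0$.
\medskip

By Claim~\ref{psi.claim}, we may pass to finite extensions of $k$. By Lemma~\ref{general.lem}(2), the curve $(f_6=0)$ is the graph of a power series $u=\xi(t)$ near the origin, and $f_4$ vanishes to order exactly 1 along it. Adjoin $\xi$ to $k$ and use $u-\xi$ as the new coordinate $u$. Then
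$$
f_4=a_0+a_1u+\dots+a_4u^4\quad\mbox{and}\quad f_6=b_1u+\dots+b_6u^6,
$$
where $a_i,b_i\in\cO_v$, $v(a_0)=e$ and $v(b_1)=0$. We still have $\theta=0$ and $w(u)>0$. Set
$$
\lambda:=\min\bigl\{\tfrac16w(u),\ \tfrac14e\bigr\}>0.
$$
After a further extension there is a $\rho\in k$ with $v(\rho)=\lambda$. The substitution
$$
u=\rho^6u',\qquad x=\rho^2x',\qquad y=\rho^3y'
$$
gives a new Weierstrass model $\cS'$. In the chart $u_0=1$, its closed fiber $\cS'_0$ has equation
$$
y'^2=x'^3+\bar a\,x'+\bar b\,u',\quad\mbox{where $\bar b\neq 0$, and $\bar a\neq 0$ iff $\lambda=e/4$.}
$$
Denote the data of Paragraph~\ref{model.say} for $\cS'$ by $D',\theta',\alpha'$. The form $du\wedge dx/y$ acquires the factor $\rho^5$. The monomial $u^ax^by^j$ acquires the factor $\rho^{6a+2b+3j}$, and $6a+2b+3j\leq 6m$. Looking at a coefficient with $v(c_{abj})=0$, we get
$$
\theta'\leq 6\lambda-5\lambda=\lambda.
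$$

Since $w(u')\geq 0$, the center of $w$ on $\cS'$ is either the base point or lies in the chart $u_0=1$. If $\bar a\neq 0$, then the singular anticanonical curves in this chart are nodal, and they correspond to the simple roots of $4\bar a^3+27\bar b^2u'^2$. If $\bar a=0$, then $w(u')=0$. So the center does not lie on $(u'=0)$, which is the only singular anticanonical curve in the chart. In all cases Lemma~\ref{lct.lem} applies at the center, and (\ref{psi.eq}) gives $\psi\leq\lambda\leq e/4$.

Finally assume that $e=r=1$. Then $w$ is integer valued on the original field, and $v(\xi)\geq 1$. Thus $w(x),w(y),w(u),w(f_4)$ are all $\geq 1$, and the equation gives
$$
w(u)=w(f_6)=w(y^2-x^3-f_4x)\geq 2.
$$
Therefore $\lambda=\frac14$ and
$$
w(u')\geq\tfrac12,\qquad w(x')\geq\tfrac12,\qquad w(y')\geq\tfrac14.
$$
The center of $w$ is thus the origin $z\in\cS'_0$, where $x',y'$ are local coordinates. Since $\bar a\neq 0$, the anticanonical curve through $z$ is smooth. By Lemma~\ref{lct.lem}(1), the divisor $D'|_{\cS'_0}$ has multiplicity $\leq 1$ at $z$. For general $\nu\in\CC$, it therefore meets $L:=(y'+\nu x'=0)$ with multiplicity $\leq 1$ at $z$. Applying inversion of adjunction twice, we see that $(\cS',\cS'_0+D'+L)$ is log canonical at $z$. Hence $w(D')+w(L)\leq\alpha'(w)$, and
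$$
\psi=\theta'+w(D')-\alpha'(w)\leq\lambda-w(L)\leq\tfrac14-\tfrac14=0.
$$
This proves Claim~\ref{cusp.claim} and the proposition.
\end{proof}

\end{document}
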